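\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{alg}{Algorithm}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
{\Large\bf Instance Optimality of an Adaptive Finite Element Method\\[1mm]
for Distributed Flux Reconstruction}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Xu and Zou proved the convergence, without a rate, of an adaptive finite element method that reconstructs a boundary flux in a diffusion system. The method uses the maximum marking strategy and prescribes one bisection per marked element. We prove that this method, with no modification, is instance optimal: at every iteration its total error is at most a constant times the total error on any bisection mesh with a fixed fraction of its additional elements. This holds in every dimension, for every positive marking parameter and with no fineness condition on the initial mesh. After finitely many iterations the constants are independent of the regularization parameter. We also prove instance optimality for D\"orfler marking with any bulk parameter less than one, and for both strategies applied to the Poisson problem.
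\end{abstract}

\section{Introduction}

In many heat transfer processes the flux through one part of the boundary cannot be measured and has to be inferred from temperatures on another part. This inverse problem is ill-posed, and is commonly solved by a Tikhonov-regularized least-squares method \cite{xiezou}. Fluxes with jumps or spikes call for locally refined meshes. Li, Xie and Zou \cite{lxz} therefore proposed an adaptive finite element method (AFEM) of the form
\begin{equation}\label{loop}
\textsf{SOLVE}\rightarrow\textsf{ESTIMATE}\rightarrow\textsf{MARK}\rightarrow\textsf{REFINE}.
\end{equation}
Xu and Zou \cite[Theorems 5.1 and 5.2]{xz} showed that, with the maximum strategy of \cite{br} in \textsf{MARK}, the errors in the state, costate and flux tend to zero, and so does the estimator.

Convergence alone does not say whether the meshes are economical. An AFEM is \emph{rate optimal} if it attains every algebraic rate that the best meshes attain. It is \emph{instance optimal} if each of its meshes is, up to constants, as good as the best mesh of comparable size. The second property implies the first and involves no approximation class.

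For direct elliptic problems, instance optimality was obtained in \cite{bdd} by adding a coarsening step to \eqref{loop}. Without coarsening, rate optimality was proved in \cite{stev,ckns} for D\"orfler marking \cite{dor} with a small bulk parameter. Diening and Storn \cite{ds} recently removed the smallness condition for the Poisson problem. Diening, Kreuzer and Stevenson \cite{dks} proved instance optimality in two dimensions for a \emph{modified} maximum strategy, which accumulates edge indicators over refinement closures; see \cite{ks,ip} for extensions. For the usual maximum strategy the best result we know is that of Y.~Li \cite{li} for the Poisson problem. It gives the optimal rate $N^{-t}$, where $N$ counts the elements, if every face of a marked element receives an interior node. If marked elements are bisected once, it gives $N^{-t}(\log N)^{2t}$. For optimal control problems, rate optimality with D\"orfler marking was proved on sufficiently fine initial meshes in \cite{gy}. General tools for nonsymmetric problems on coarse meshes were developed in \cite{bhp,feischl}.

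In this work we prove that the algorithm of \cite{lxz,xz} is instance optimal (Theorem \ref{main}), with constants that eventually do not depend on the regularization parameter (Theorem \ref{robust}). The proof covers D\"orfler marking and the Poisson problem as well (Theorems \ref{dorfler} and \ref{poisson}). In particular it removes the logarithm in \cite{li}. To our knowledge, instance optimality of \eqref{loop} with either standard strategy was not known even for the Poisson problem in two dimensions. The analysis differs from earlier work in three respects.
\begin{itemize}
\item The optimality system is not symmetric positive definite, so its Galerkin increments are not orthogonal. Stability alone gives a quasi-orthogonality whose constant grows with the number of steps \cite{feischl}. We obtain a uniform constant because the coupling belongs to a Schatten class.
\item After a single bisection there is no discrete lower bound, and a marked element need not reduce the error. This is the source of the logarithm in \cite{li}. We prove an $\ell^s$-estimate, $s<2$, for the changes of the indicators. Diening and Storn \cite{ds} proved such an estimate for two fixed meshes. Ours allows each element to be observed at a different iteration, and has a different proof.
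\item Rate optimality proofs compare the current mesh with an optimal mesh. We compare it with the common coarsening of an optimal mesh and a \emph{later adaptive mesh}. Each bisection of the optimal mesh is then charged at most twice. This was suggested by Zhang's analysis of orthogonal matching pursuit \cite{zhang}. It relies on Veeser's localization of the best error \cite{veeser}, which plays the role of the lower diamond estimate of \cite{dks}.
\end{itemize}

The proof has three steps. We first show that the Galerkin increments are almost orthogonal and almost local. We then bound the indicators of marked elements, from above in sum and from below individually. Finally we compare the two bounds to count the marked elements.

Sections 2 and 3 describe the problem and the algorithm. Section 4 studies the increments. Section 5 contains the main results and their generalizations.

We write $\|\cdot\|_{m,\omega}$ for the norm of $H^m(\omega)$ and $(\cdot,\cdot)_\omega$ for the $L^2$ product, and omit $\omega=\Omega$. The constants hidden in $\lesssim$ and $\approx$ depend only on the domain and its boundary parts, the initial mesh, the coefficients $\alpha,\gamma$ and the regularization parameter $\beta$. We write $\lesssim_0$ and $\approx_0$ when they do not depend on $\beta$.

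\section{Mathematical formulations}

Let $\Omega\subset\mathbb{R}^d$, $d\ge2$, be a bounded connected Lipschitz polyhedron. Its boundary $\Gamma$ is the disjoint union of an accessible part $\Gamma_a$ and an inaccessible part $\Gamma_i$, both of positive measure. Let $\alpha,\gamma,\beta$ be positive constants, $f\in L^2(\Omega)$ and $u_a,z\in L^2(\Gamma_a)$. The form $a(u,\phi)=(\alpha\nabla u,\nabla\phi)+(\gamma u,\phi)_{\Gamma_a}$ is an equivalent inner product on $H^1(\Omega)$. A flux $q\in L^2(\Gamma_i)$ determines a temperature $u(q)\in H^1(\Omega)$ by
\begin{equation}\label{state}
a(u(q),\phi)=(f,\phi)+(\gamma u_a,\phi)_{\Gamma_a}-(q,\phi)_{\Gamma_i}\quad\forall\,\phi\in H^1(\Omega).
\end{equation}
The flux $q^*$ reconstructed from the measurement $z$ is the unique minimizer of
\begin{equation}\label{tikhonov}
\tfrac12\|u(q)-z\|_{0,\Gamma_a}^2+\tfrac\beta2\|q\|_{0,\Gamma_i}^2 .
\end{equation}
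With $u^*=u(q^*)$, the costate $p^*$ solves $a(p^*,v)=(u^*-z,v)_{\Gamma_a}$ for all $v\in H^1(\Omega)$, and optimality means $\beta q^*=p^*$ on $\Gamma_i$; see \cite{lxz,xz}.

For a conforming triangulation $\T$, let $V_\T$ be the space of continuous piecewise affine functions. The discrete problem is \eqref{state}--\eqref{tikhonov} with $V_\T$ in place of $H^1(\Omega)$ and with $q\in V_\T|_{\Gamma_i}$. Its state, costate and flux $(u_\T,p_\T,q_\T)$ again satisfy $\beta q_\T=p_\T$ on $\Gamma_i$.

We can thus eliminate the flux. Put $H=H^1(\Omega)^2$, $\V_\T=V_\T^2$ and, for $W=(w_1,w_2)$ and $\Phi=(\phi_1,\phi_2)$,
\[
A(W,\Phi)=a(w_1,\phi_1)+a(w_2,\phi_2),\qquad
b(W,\Phi)=\beta^{-1}(w_2,\phi_1)_{\Gamma_i}-(w_1,\phi_2)_{\Gamma_a}.
\]
Let $B=A+b$, and give $H$ the inner product $A$ and its norm $\|\cdot\|_A$. Then $U^*=(u^*,p^*)$ satisfies
\begin{equation}\label{system}
B(U^*,\Phi)=(f,\phi_1)+(\gamma u_a,\phi_1)_{\Gamma_a}-(z,\phi_2)_{\Gamma_a}\quad\forall\,\Phi\in H,
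\end{equation}
and $U_\T=(u_\T,p_\T)$ is its Galerkin approximation in $\V_\T$. The following standard argument gives stability on every mesh.

\begin{lem}\label{infsup}
Let $\V=H$ or $\V=\V_\T$. Then $\|W\|_A\lesssim\sup\{B(W,\Phi):\Phi\in\V,\ \|\Phi\|_A=1\}$ for all $W\in\V$. On $\V_\T$ the same holds for the transposed form.
\end{lem}

\begin{proof}
Call the supremum $S$. The choice $\Phi=(w_2,-w_1)$ gives $\beta^{-1}\|w_2\|_{0,\Gamma_i}^2+\|w_1\|_{0,\Gamma_a}^2\le S\|W\|_A$. Hence
\[
\|W\|_A^2=B(W,W)-b(W,W)\lesssim S\|W\|_A+(S\|W\|_A)^{1/2}\|W\|_A,
\]
which proves the first claim. The second follows because a square matrix and its transpose have the same singular values.
\end{proof}

\section{A posteriori error estimation and the adaptive algorithm}

Let $\T_0$ be a conforming triangulation that resolves $\Gamma_a$ and $\Gamma_i$. We label it for newest vertex bisection as in \cite{dgs}, which is always possible; a labeling with the matching condition of \cite{stev1} serves equally well. Let $\TT$ be the set of conforming meshes obtained from $\T_0$ by bisection, and write $\T\le\T'$ if $\T'$ refines $\T$. Let $\Bc(\T)$ be the set of all simplices bisected on the way from $\T_0$ to $\T$, so that $\#\Bc(\T)=\#\T-\#\T_0$. We use the following facts from \cite{bdd,stev1,dgs}.
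\begin{itemize}
\item[(B1)] $\TT$ is uniformly shape regular. The mesh $\U_l$ obtained from $\T_0$ by $dl$ generations of bisection belongs to $\TT$. We call its elements \emph{cells of level $l$}; their diameters are $\approx_0 2^{-l}$.
\item[(B2)] For $\T,\T'\in\TT$ there are meshes $\T\vee\T'$ and $\T\wedge\T'$ in $\TT$ whose sets of bisected simplices are $\Bc(\T)\cup\Bc(\T')$ and $\Bc(\T)\cap\Bc(\T')$. Each of their elements belongs to $\T$ or to $\T'$.
\item[(B3)] If $\T\le\T'$, then $\T'$ is reached from $\T$ within $\TT$ by \emph{elementary refinements}. Each of these bisects all elements around one edge at the midpoint of that edge. They are the steps of the recursive closure routine.
\item[(B4)] If, for each $j$, $\T_{j+1}$ is the coarsest conforming refinement of $\T_j$ in which the elements of $\M_j\subset\T_j$ are bisected, then $\#\T_k-\#\T_0\lesssim_0\sum_{j<k}\#\M_j$.
\end{itemize}
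Put $h_T=|T|^{1/d}$ for an element $T$ and $h_F=|F|^{1/(d-1)}$ for a face $F$. Let $D_T$ be the union of the elements touching $T$. Since $\Omega$ is Lipschitz, the elements around a vertex are connected through faces containing that vertex, and their sizes are comparable. We denote by $E_\T$ the $L^2$-projection onto piecewise constants on $\T$, and put $E_l=E_{\U_l}$.

For $W\in\V_\T$ the face residual of \cite{lxz,xz} is the vector
\[
J_F(W)=\begin{cases}
[\alpha\partial_nW],&F\not\subset\Gamma,\\
(\gamma u_a-\gamma w_1,\ w_1-z-\gamma w_2)-\alpha\partial_nW,&F\subset\bar\Gamma_a,\\
(-\beta^{-1}w_2,\ 0)-\alpha\partial_nW,&F\subset\bar\Gamma_i,
\end{cases}
\]
where $[\cdot]$ is the jump. The element residuals reduce to $f$ and $0$, so the indicator is
\[
\eta(T;W)^2=h_T^2\|f\|_{0,T}^2+\sum_{F\subset\partial T}h_F\|J_F(W)\|_{0,F}^2 .
\]
We write $\eta_\T(T)=\eta(T;U_\T)$, $\eta_\T(\M)^2=\sum_{T\in\M}\eta_\T(T)^2$ and $\eta_\T=\eta_\T(\T)$. A subscript $k$ stands for $\T_k$.

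\begin{alg}[\cite{lxz,xz}]\label{afem}
Fix $\theta\in(0,1]$. For $k=0,1,2,\dots$ do the following.
\begin{enumerate}
\item \emph{\textsf{(SOLVE)}} Compute $(u_k,p_k,q_k)$ on $\T_k$.
\item \emph{\textsf{(ESTIMATE)}} Compute $\eta_k(T)$ for all $T\in\T_k$, and stop if $\eta_k=0$.
\item \emph{\textsf{(MARK)}} Choose any nonempty set $\M_k\subset\T_k$ with
\begin{equation}\label{maxmark}
\eta_k(T)\ge\theta\max_{T'\in\T_k}\eta_k(T')\quad\forall\,T\in\M_k.
\end{equation}
\item \emph{\textsf{(REFINE)}} Let $\T_{k+1}$ be the coarsest conforming refinement of $\T_k$ in which every $T\in\M_k$ is bisected.
\end{enumerate}
\end{alg}

As in \cite{ckns,dks}, a mesh is judged by its \emph{total error} $\E(\T)$, given by
\begin{align*}
\E(\T)^2&=\|u^*-u_\T\|_1^2+\|p^*-p_\T\|_1^2+\|q^*-q_\T\|_{0,\Gamma_i}^2+\osc_\T^2,\\
\osc_\T^2&=\sum_{T\in\T}h_T^2\|f-E_\T f\|_{0,T}^2+\sum_{F\subset\bar\Gamma_a}h_F\big(\|u_a-\pi_Fu_a\|_{0,F}^2+\|z-\pi_Fz\|_{0,F}^2\big).
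\end{align*}
Here $\pi_F$ is the $L^2(F)$-projection onto affine functions. We shall compare $\E(\T)^2$ with
\[
e(\T)=\|\nabla U^*-E_\T\nabla U^*\|_0^2+\osc_\T^2 .
\]

For this we use a construction of Veeser \cite{veeser}, whose short proof we recall. Given $W\in H$, let $\ell_T$ be the affine function with the same mean and the same mean gradient on $T$ as $W$. For each vertex $y$ choose any element $T_y\ni y$, and define $\Pi W\in\V_\T$ by $\Pi W(y)=\ell_{T_y}(y)$.

\begin{lem}\label{interp}
For all $\T\in\TT$ and $T\in\T$,
\[
h_T^{-1}\|W-\Pi W\|_{0,T}+\|\nabla(W-\Pi W)\|_{0,T}\lesssim_0\|\nabla W-E_\T\nabla W\|_{0,D_T}.
\]
\end{lem}

\begin{proof}
By the Poincar\'e and trace inequalities, $h_T^{-1}\|W-\ell_T\|_{0,T}$ and $h_T^{-1/2}\|W-\ell_T\|_{0,\partial T}$ are bounded by a multiple of $\|\nabla(W-\ell_T)\|_{0,T}=\|\nabla W-E_\T\nabla W\|_{0,T}$. If $T'$ and $T''$ share a face $F\ni y$, it follows that
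\[
h_F^{d/2-1}|\ell_{T'}(y)-\ell_{T''}(y)|\lesssim_0h_F^{-1/2}\|\ell_{T'}-\ell_{T''}\|_{0,F}\lesssim_0\|\nabla W-E_\T\nabla W\|_{0,T'\cup T''}.
\]
Connecting $T$ to $T_y$ through such faces bounds the nodal values of $\ell_T-\Pi W$ on $T$. Scaling completes the proof.
\end{proof}

\begin{lem}\label{equiv}
For $\T,\T'\in\TT$ we have $e(\T)\le\E(\T)^2$ and
\begin{gather}
e(\T)\approx\E(\T)^2\approx\eta_\T^2,\label{eeq}\\
e(\T')\le e(\T)\ \text{ if }\T\le\T',\qquad e(\T\wedge\T')\le e(\T)+e(\T').\label{elattice}
\end{gather}
\end{lem}

\begin{proof}
The first inequality holds because $\nabla U_\T$ is piecewise constant. The usual upper and lower bounds for a residual \cite{ver}, applied to each component, read
\begin{equation}\label{residual}
\eta_\T\approx_0\|B(U^*-U_\T,\cdot)\|_{H'}+\osc_\T .
\end{equation}
Here we used that $J_F(U_\T)$ differs from the data by an affine function. By Lemma \ref{infsup}, the dual norm is equivalent to $\|U^*-U_\T\|_A$, and this is equivalent to the distance from $U^*$ to $\V_\T$. Also $\|q^*-q_\T\|_{0,\Gamma_i}\lesssim\|p^*-p_\T\|_1$. Lemma \ref{interp} now gives \eqref{eeq}.

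Next, $e(\T)$ is a sum over $T\in\T$ of nonnegative numbers that depend on $T$ but not on $\T$. The number for $T$ is at least the sum of those for its children. Together with (B2) this proves \eqref{elattice}.
\end{proof}

\section{Galerkin increments}\label{secinc}

Fix a chain $\Sc_0\le\Sc_1\le\dots\le\Sc_J$ of elementary refinements in $\TT$. In this section $\V_\lambda=\V_{\Sc_\lambda}$, and $P_\lambda$ is the $A$-orthogonal projection onto $\V_\lambda$. An \emph{increment at step $\lambda$} is a function $\delta\in\V_\lambda$ with $B(\delta,\Phi)=0$ for all $\Phi\in\V_{\lambda-1}$. The difference $U_{\Sc_\lambda}-U_{\Sc_{\lambda-1}}$ is an example. We use only the discrete stability of Lemma \ref{infsup} and the bound $|b(W,\Phi)|\lesssim\int_\Gamma|W||\Phi|$. All results of this section therefore hold also for the transposed form, and for $A$ in place of $B$.

Our first lemma is in the spirit of the factorization theory of Gohberg and Krein \cite{gk}; triangular truncation was applied to AFEM by Feischl \cite{feischl}. Let $\|\cdot\|_{S_r}$ denote the $\ell^r$-norm of the singular values. We need Matsaev's theorem \cite[Chapter III]{gk}: for $1<r<\infty$, the map taking a square matrix to its strictly upper triangular part is bounded in $S_r$, uniformly in the size of the matrix.

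\begin{lem}\label{riesz}
If $\delta_\lambda$ is an increment at step $\lambda$ for $1\le\lambda\le J$, then $\|\sum_\lambda\delta_\lambda\|_A^2\approx\sum_\lambda\|\delta_\lambda\|_A^2$.
\end{lem}

\begin{proof}
Define $G:H\to H$ by $A(GW,\Phi)=b(W,\Phi)$, so that $\|GW\|_A\lesssim\|W\|_{0,\Gamma}$. On the kernel of $E_l$, which has codimension $\lesssim2^{dl}$, we have $\|W\|_{0,\Gamma}\lesssim2^{-l/2}\|W\|_A$. Hence the $n$-th singular value of $G$ is $\lesssim n^{-1/(2d)}$, and $\|G\|_{S_{3d}}\lesssim1$. It follows that $\|G|_X\|_{S_{6d}}\lesssim\|G|_X\|^{1/2}$ for every closed subspace $X$.

Consider normalized increments $\psi_\lambda\in X$ at distinct steps, and let $\Xi c=\sum_\lambda c_\lambda\psi_\lambda$ for $c\in\ell^2$. For $\mu<\lambda$ we have $A(\psi_\lambda,\psi_\mu)=-A(G\psi_\lambda,\psi_\mu)$. Thus $\Xi^*\Xi=I-N-N^T$, where $N$ is the strictly upper triangular part of $\Xi^*G\Xi$. Matsaev's theorem gives $\|N\|\lesssim\|\Xi\|^2\|G|_X\|^{1/2}$. So there is a constant $\eps_1>0$ such that $\|G|_X\|\le\eps_1$ implies $\|N\|\le\|\Xi\|^2/8$, and then $\|\Xi\|^2\le4/3$. We have shown that
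\begin{equation}\label{gram}
\|G|_X\|\le\eps_1\quad\Longrightarrow\quad\|\Xi^*\Xi-I\|\le1/3 .
\end{equation}

If $W\in H$ and $B(W,\cdot)=0$ on $\V_i$, then $B(P_iW,\cdot)=-b(W-P_iW,\cdot)$ on $\V_i$. By Lemma \ref{infsup},
\begin{equation}\label{coarsepart}
\|P_iW\|_A\lesssim\|G(W-P_iW)\|_A .
\end{equation}
For $X=\{W\in\V_j:B(W,\cdot)=0\text{ on }\V_i\}$ this gives $\|G|_X\|\lesssim\|G(P_j-P_i)\|$. Hence \eqref{gram} applies to the steps $i<\lambda\le j$ if $\|G(P_j-P_i)\|\le\eps_2$, for a suitable constant $\eps_2>0$.

Divide the steps into consecutive intervals $(i,j]$, ending each one as soon as $\|G(P_j-P_i)\|>\eps_2$ or $j=J$. Each interval but the last yields a unit vector $W$ in the range of $P_j-P_i$ with $\|GW\|_A>\eps_2$. These vectors are orthonormal, so there are at most $(\|G\|_{S_{3d}}/\eps_2)^{3d}$ of them. We apply \eqref{gram} to each interval without its last step. The triangle inequality then gives $\|\sum\delta_\lambda\|_A^2\lesssim\sum\|\delta_\lambda\|_A^2$.

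For the converse, let $Z\in\V_\lambda$ solve $B(\cdot,Z)=A(\cdot,\delta_\lambda)$ on $\V_\lambda$, and let $Z'\in\V_{\lambda-1}$ solve the same equation on $\V_{\lambda-1}$. Then $\zeta_\lambda=Z-Z'$ is an increment for the transposed form, and $\|\zeta_\lambda\|_A\lesssim\|\delta_\lambda\|_A$. Moreover $B(\delta_\lambda,\zeta_\lambda)=\|\delta_\lambda\|_A^2$, and $B(\delta_\mu,\zeta_\lambda)=0$ for $\mu\ne\lambda$. The bound just proved, applied to the $\zeta_\lambda$, gives
\[
\sum\|\delta_\lambda\|_A^2=B\Big(\sum\delta_\lambda,\sum\zeta_\lambda\Big)\lesssim\Big\|\sum\delta_\lambda\Big\|_A\Big(\sum\|\delta_\lambda\|_A^2\Big)^{1/2}.\qedhere
\]
\end{proof}

We turn to locality. For $x\in\bar\Omega$ let $O(x,R)=\{y\in\bar\Omega:|y-x|\le R\}$. We call $W\in\V_\T$ \emph{discrete harmonic} in $O(x,R)$ if $B(W,\Phi)=0$ for all $\Phi\in\V_\T$ supported there. For $W\in H$ put $\mathcal DW=(W,\nabla W)$. For a cell $K$ of level $l$, with barycenter $x_K$, define the seminorms
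\[
|W|_K'=2^{-l/2}\|[E_l\nabla W]\|_{0,\partial K},\qquad
|W|_K=|W|_K'+(1+\beta^{-1})2^{-l/2}\|W\|_{0,\partial K\cap\Gamma},
\]
where the jump on $\Gamma$ means the trace. The next lemma is an interior regularity estimate on arbitrarily graded meshes. Its proof applies the contraction argument of \cite{ckns} to the levels $l$.

\begin{lem}\label{interior}
There are $\sigma\in(0,1/4)$ and $\eps_0\in(0,1)$, independent of $\beta$, with the following property. Let $\T\in\TT$ and $0<R\le\operatorname{diam}\Omega$, and let $W\in\V_\T$ be discrete harmonic in $O(x,2R)$. If $2^{-l}\le\eps_0R$ and $0<r\le R/2$, then
\begin{align}
\|\mathcal DW-E_l\mathcal DW\|_{0,O(x,R/2)}&\lesssim(2^lR)^{-\sigma}\|W\|_{1,O(x,2R)},\label{regA}\\
\Big(\sum_{K\in\U_l,\ x_K\in O(x,R/2)}|W|_K^2\Big)^{1/2}&\lesssim(2^lR)^{-\sigma}\|W\|_{1,O(x,2R)},\label{regB}\\
\|W\|_{1,O(x,r)}&\lesssim(r/R)^{\sigma/2}\|W\|_{1,O(x,2R)}.\label{regC}
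\end{align}
\end{lem}

\begin{proof}
We may assume $\|W\|_{1,O(x,2R)}=1$. Let $0\le\chi\le1$ be a cutoff that equals $1$ on $O(x,R)$, is supported in $O(x,3R/2)$ and satisfies $|\nabla\chi|\le2/R$. Put $g=\chi\nabla W$ and
\[
\eps=(2^lR)^{-1},\qquad t_l=\|g-E_lg\|_0,\qquad Y_l^2=2^{-l}\sum_{F\text{ face of }\U_l}\|[E_lg]\|_{0,F}^2 .
\]
Let $l_0$ be the first level with $2^{-l_0}\le\eps_0R$. We take $\eps_0$ so small that $2^{-l_0}\approx_0R$ and that, for $l\ge l_0$, all cells and patches used below lie in $O(x,2R)$. We also require that the cells meeting $O(x,R/2)$, and their neighbors, lie in $O(x,R)$.

\emph{Step 1.} We claim that, for $l\ge l_0$,
\begin{equation}\label{hole}
t_l^2\le C_1Y_l^2+C\eps^{1/2},\qquad C_1\lesssim_01 .
\end{equation}
Let $\Pi$ be the operator of Lemma \ref{interp} on $\T^l=\T\wedge\U_l$, with $T_y$ chosen in $\T^l\cap\T$ whenever possible. Then $\Phi=W-\Pi W\in\V_\T$ vanishes on the elements of $\T^l\cap\T$. The other elements of $\T^l$ are cells of level $l$; let $D$ be the union of those that meet the support of $\chi$. Note that $E_{\T^l}\nabla W=E_l\nabla W$. For a cell $K\subset D$, with patch $D_K$ in $\T^l$, the cutoff varies by $O(\eps)$ on $D_K$. Therefore
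\[
\big(\max_K\chi\big)\|\nabla W-E_l\nabla W\|_{0,D_K}\le\|g-E_lg\|_{0,D_K}+C\eps\|\nabla W\|_{0,D_K}.
\]
Lemma \ref{interp} and the finite overlap of the patches give
\begin{equation}\label{phibounds}
2^l\|\Phi\|_{0,D}+\|\nabla\Phi\|_{0,D}\lesssim_01,\qquad
2^l\|\chi\Phi\|_0+\|\nabla(\chi\Phi)\|_0\lesssim_0t_l+\eps .
\end{equation}
Since $\nabla\Pi W$ is constant on each cell,
\[
(g-E_lg,\chi\nabla\Pi W)=(g-E_lg,(\chi-E_l\chi)\nabla\Pi W)=O(\eps).
\]
Using this and $R^{-1}\|\Phi\|_{0,D}\lesssim\eps$, we obtain
\begin{equation}\label{tsplit}
t_l^2=(g-E_lg,\chi\nabla W)=(\nabla W,\chi^2\nabla\Phi)-(E_lg,\nabla(\chi\Phi))+O(\eps).
\end{equation}
Integration by parts on each cell, the trace inequality and \eqref{phibounds} show that
\[
|(E_lg,\nabla(\chi\Phi))|\lesssim_0Y_l(t_l+\eps).
\]

For the other term, let $\Psi\in\V_\T$ be the nodal interpolant of $\chi^2\Phi$. It is supported in $D$. On an element $T\in\T$ the function $\chi^2$ differs from a constant by $O(h_T/R)$. Inverse estimates thus give $\|\nabla\Psi-\chi^2\nabla\Phi\|_{0,T}\lesssim R^{-1}\|\Phi\|_{0,T}$ and $\|\Psi\|_{0,T}\lesssim\|\Phi\|_{0,T}$. Since $B(W,\Psi)=0$,
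\[
|(\nabla W,\chi^2\nabla\Phi)|\lesssim\eps+\|W\|_{0,\Gamma\cap D}\|\Psi\|_{0,\Gamma}.
\]
The trace inequality on cells of level $l_0$ gives $\|W\|_{0,\Gamma\cap D}\lesssim R^{-1/2}$. On cells of level $l$ it gives $\|\Psi\|_{0,\Gamma}\lesssim2^{-l/2}$, by \eqref{phibounds}. The product is $\lesssim\eps^{1/2}$. Now \eqref{hole} follows from \eqref{tsplit} and Young's inequality.

\emph{Step 2.} The function $E_lg$ jumps only across faces of $\U_l$. With an inverse estimate this gives $Y_{l+1}\le2^{-1/2}Y_l+C\|E_{l+1}g-E_lg\|_0$, and so
\[
Y_{l+1}^2\le\tfrac34Y_l^2+C_2(t_l^2-t_{l+1}^2),\qquad C_2\lesssim_01 .
\]
For $Z_l=Y_l^2+C_2t_l^2$ we deduce from \eqref{hole} that
\[
Z_{l+1}\le Z_l-\tfrac14Y_l^2\le\Big(1-\frac1{4(1+C_1C_2)}\Big)Z_l+C(2^lR)^{-1/2}.
\]
As $Z_{l_0}\lesssim1$, we get $Z_l\lesssim(2^lR)^{-2\sigma}$ for some $\sigma\in(0,1/4)$ that depends only on $C_1C_2$.

\emph{Step 3.} The bound for $t_l$ and the Poincar\'e inequality give \eqref{regA}. The bound for $Y_l$ gives the jump part of \eqref{regB}. The boundary part is $\lesssim2^{-l/2}R^{-1/2}$, by the trace inequality on level $l_0$. For \eqref{regC}, take the first $l$ with $2^{-l}\le\eps_0\sqrt{rR}$. Then $\|E_l\mathcal DW\|_{0,O(x,r)}\lesssim(2^lr)^{d/2}\lesssim(r/R)^{d/4}$, and \eqref{regA} bounds the remainder.
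\end{proof}

Let $x_\lambda$ and $h_\lambda$ be the midpoint and the length of the edge bisected at step $\lambda$, and let $\omega_\lambda$ be the union of the elements around that edge. Put
\[
\rho_\lambda(x)=h_\lambda+|x-x_\lambda|,\qquad\Lambda(x,R)=\{\lambda:\rho_\lambda(x)\ge24R\}.
\]
For the rest of the section, $\psi_\lambda$ is an increment at step $\lambda$ with $\|\psi_\lambda\|_A\le1$. The second estimate below expresses that the far fields of all increments lie close to a space of bounded dimension. This idea is familiar from hierarchical matrices \cite{bh}.

\begin{lem}\label{far}
For $\lambda\in\Lambda(x,R)$, the function $\psi_\lambda\in\V_\lambda$ is discrete harmonic in $O(x,4R)$, and
\begin{equation}\label{decay}
\|\psi_\lambda\|_{1,O(x,R)}\lesssim\big(h_\lambda/\rho_\lambda(x)\big)^{\sigma/2}.
\end{equation}
Moreover,
\begin{equation}\label{tracebound}
\sum_{\lambda\in\Lambda(x,R)}\|\psi_\lambda\|_{1,O(x,R)}^2\lesssim1 .
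\end{equation}
\end{lem}

\begin{proof}
An element of $\Sc_\lambda$ in $\omega_\lambda$ contains $x_\lambda$ and has diameter at least $h_\lambda/2$. If it lay in $O(x,4R)$, we would have $\rho_\lambda(x)\le20R$. So every $\Phi\in\V_\lambda$ supported in $O(x,4R)$ vanishes on $\omega_\lambda$, and hence belongs to $\V_{\lambda-1}$. This proves the first claim.

For \eqref{decay}, write $\rho=\rho_\lambda(x)$. We may assume that $h_\lambda/\rho$ is so small that $|x-x_\lambda|\ge\rho/2$ and $\omega_\lambda\subset O(x_\lambda,Ch_\lambda)$ with $Ch_\lambda\le\rho/16$. Let $Z\in\V_\lambda$ solve
\[
B(\Phi,Z)=(\mathcal D\Phi,\mathcal D\psi_\lambda)_{O(x,R)}\quad\forall\,\Phi\in\V_\lambda .
\]
Then $\|Z\|_1\lesssim\|\psi_\lambda\|_{1,O(x,R)}$, and $Z$ is discrete harmonic for the transposed form in $O(x_\lambda,\rho/4)$. Let $IZ\in\V_{\lambda-1}$ be its nodal interpolant. The difference $Z-IZ$ is a multiple of the hat function at $x_\lambda$, and $\|Z-IZ\|_1\lesssim\|\nabla Z\|_{0,\omega_\lambda}$ by scaling. Thus \eqref{regC} gives
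\[
\|\psi_\lambda\|_{1,O(x,R)}^2=B(\psi_\lambda,Z-IZ)\lesssim\|\nabla Z\|_{0,\omega_\lambda}\lesssim(h_\lambda/\rho)^{\sigma/2}\|\psi_\lambda\|_{1,O(x,R)}.
\]

Let $S$ be the supremum of the sum in \eqref{tracebound} over all $x$ and $R$. It is finite because the chain is finite. By Lemma \ref{riesz} and duality, $\sum_\lambda|\ell(\psi_\lambda)|^2\lesssim\|\ell\|_{H'}^2$ for all $\ell\in H'$. In particular $\sum_\lambda\|E_l\mathcal D\psi_\lambda\|_{0,K}^2\lesssim1$ for each cell $K$ of level $l$.

Fix $x$ and $R$ with $\Lambda(x,R)\ne\emptyset$. Cover $O(x,4R)$ by a bounded number of sets $O(y,R/2)$ with $y\in O(x,4R)$. For each of them $\Lambda(x,R)\subset\Lambda(y,R/2)$. Applying \eqref{regA} with $2R$ in place of $R$, we find for $2^{-l}\le\eps_0R$ that
\[
\sum_{\lambda\in\Lambda(x,R)}\|\psi_\lambda\|_{1,O(x,R)}^2\le C(2^lR)^d+C(2^lR)^{-2\sigma}S .
\]
Take the first such $l$ with $C(2^lR)^{-2\sigma}\le1/2$. Then $2^lR\lesssim1$, so $S\le C'+S/2$.
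\end{proof}

We can now prove the main result of this section. Let $L=200/\eps_0$. Define a matrix $M$, with one row for each cell of each level and one column for each step, by
\begin{equation}\label{matrix}
M(K,\lambda)=\begin{cases}|\psi_\lambda|_K,&\rho_\lambda(x_K)\ge L2^{-l},\\0,&\text{otherwise},\end{cases}\qquad K\in\U_l .
\end{equation}

\begin{thm}\label{ls}
There is $s\in(1,2)$, independent of $\beta$, such that $\|M\|_{\ell^s\to\ell^s}\lesssim1$.
\end{thm}

\begin{proof}
To each pair $(K,\lambda)$ in the first case of \eqref{matrix} attach the integers $i,m,n$ with
\[
2^{-i}\le\rho_\lambda(x_K)<2^{1-i},\qquad l=i+m,\qquad2^{-i-n}\le h_\lambda<2^{1-i-n}.
\]
Then $m,n\ge0$. Write $M=\sum_{m,n}M_{mn}$ accordingly.

For each $i$ put $R_i=2^{-i}/100$, and partition $\mathbb{R}^d$ into congruent cubes $Q$ of diameter $R_i/2$. Split $M_{mn}$ into blocks indexed by $(i,Q)$, where $x_K\in Q$. Each row meets at most one block. Each column meets a bounded number of blocks, because $\lambda$ and $n$ determine $i$, and $Q$ is within distance $2^{1-i}$ of $x_\lambda$. A block has $\lesssim2^{dm}$ rows.

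Fix a block and a point $y\in Q\cap\bar\Omega$. Its rows satisfy $x_K\in O(y,R_i/2)$ and $2^{-l}\le\eps_0R_i$. Its columns satisfy $\rho_\lambda(y)\ge99R_i$, so they lie in $\Lambda(y,2R_i)$. By Lemma \ref{far} and \eqref{regB}, column $\lambda$ of the block has Euclidean norm
\[
\lesssim2^{-\sigma m}\|\psi_\lambda\|_{1,O(y,2R_i)}.
\]
By \eqref{tracebound}, the Frobenius norm of the block is $\lesssim2^{-\sigma m}$. By \eqref{decay} and the Cauchy--Schwarz inequality, its column sums are $\lesssim2^{dm/2-\sigma n/2}$. Hence
\begin{equation}\label{twobounds}
\|M_{mn}\|_{\ell^2\to\ell^2}\lesssim2^{-\sigma m},\qquad\|M_{mn}\|_{\ell^1\to\ell^1}\lesssim2^{dm/2-\sigma n/2}.
\end{equation}
Let $\vartheta=\sigma/(2d)$ and $s=2/(1+\vartheta)$. The Riesz--Thorin theorem gives $\|M_{mn}\|_{\ell^s\to\ell^s}\lesssim2^{-\sigma m/2-\vartheta\sigma n/2}$, which is summable over $m$ and $n$.
\end{proof}

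\section{Instance optimality}

Section 5.1 turns Theorem \ref{ls} into bounds for the indicators that hold for any marking. Section 5.2 proves the main results, and section 5.3 extends them.

\subsection{Preliminaries}

\begin{lem}\label{change}
Let $\Sc_0\le\dots\le\Sc_J$ be a chain of elementary refinements and $\mathcal K$ a set of simplices. Suppose each $T\in\mathcal K$ is assigned an index $\nu(T)$ with $T\in\Sc_{\nu(T)}$. Then
\[
\sum_{T\in\mathcal K}\big|\eta(T;U_{\Sc_{\nu(T)}})-\eta(T;U_{\Sc_0})\big|^s\lesssim J^{1-s/2}\eta_{\Sc_0}^s .
\]
\end{lem}

\begin{proof}
Write $U_{\Sc_\lambda}-U_{\Sc_{\lambda-1}}=c_\lambda\psi_\lambda$, where $c_\lambda$ is the $A$-norm of the left side, and $\psi_\lambda=0$ if $c_\lambda=0$. Lemmas \ref{riesz} and \ref{equiv} give $\|c\|_{\ell^2}\lesssim\|U_{\Sc_J}-U_{\Sc_0}\|_A\lesssim\eta_{\Sc_0}$.

Fix $T\in\mathcal K$ and put $\nu=\nu(T)$. We claim that $\rho_\lambda(y)\gtrsim_0h_T$ for all $y\in T$ and $\lambda\le\nu$. The point $x_\lambda$ is a vertex of some $T'\in\Sc_\nu$ with $h_{T'}\lesssim_0h_\lambda$. If it is also a vertex of $T$, then $h_T\approx_0h_{T'}$ and the claim holds. Otherwise, the sum of the hat functions of $\Sc_\nu$ at the vertices of $T$ equals $1$ at $y$ and $0$ at $x_\lambda$. Its gradient is $\lesssim_0h_T^{-1}$ and $\Omega$ is Lipschitz, so $|y-x_\lambda|\gtrsim_0h_T$.

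If $T$ has generation $g$, put $l(T)=\lceil g/d\rceil+l_*$. We fix $l_*\lesssim_01$ so large that $T$ and its neighbors in $\Sc_\nu$ are unions of cells of level $l(T)$, and that $\rho_\lambda\ge L2^{-l(T)}$ on $T$ for $\lambda\le\nu$. The triangle inequality then gives
\[
\big|\eta(T;U_{\Sc_\nu})-\eta(T;U_{\Sc_0})\big|\lesssim_0\sum_K|U_{\Sc_\nu}-U_{\Sc_0}|_K\le\sum_K(Mc)_K,
\]
where $K$ runs over the cells of level $l(T)$ in $T$. Their number is bounded, and each cell is used by at most $d$ simplices $T$. By Theorem \ref{ls}, the sum in the lemma is $\lesssim\|c\|_{\ell^s}^s\le J^{1-s/2}\|c\|_{\ell^2}^s$.
\end{proof}

The next lemma replaces the missing discrete lower bound.

\begin{lem}\label{upper}
For any choice of the marked sets and any $k<k'$,
\[
\sum_{j=k}^{k'-1}\sum_{T\in\M_j}\eta_j(T)\lesssim(\#\T_{k'}-\#\T_k)^{1/2}\eta_k .
\]
\end{lem}

\begin{proof}
Put $n=\#\T_{k'}-\#\T_k$. The sets $\M_j$ are disjoint, and their union $\mathcal K$ has at most $n$ members. By (B3) there is a chain of at most $n$ elementary refinements from $\T_k$ to $\T_{k'}$ that passes through all the $\T_j$. Lemma \ref{change} and H\"older's inequality give
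\[
\sum_j\sum_{T\in\M_j}|\eta_j(T)-\eta(T;U_k)|\lesssim n^{1-1/s}n^{1/s-1/2}\eta_k=n^{1/2}\eta_k .
\]
The gradient of $U_k$ does not jump inside an element $\hat T\in\T_k$. Hence the sum of $\eta(T;U_k)^2$ over the descendants $T$ of $\hat T$ after $g$ generations is $\lesssim_02^{-g/d}\eta_k(\hat T)^2$. Summing over $g\ge0$ and $\hat T$, we get $\sum_{T\in\mathcal K}\eta(T;U_k)^2\lesssim_0\eta_k^2$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

The following lemma is a form of the estimator concentration of \cite{ds}. We deduce it from the $\ell^s$-bound much as is done there.

\begin{lem}\label{lower}
Let $\T\le\T'$, $\mu=\#\T'-\#\T$ and $\tau\ge0$. Then
\[
\eta_\T\big(\{T\in\T:\eta_\T(T)\le\tau\}\big)\le\eta_{\T'}+C(\tau\sqrt\mu)^{1-s/2}\eta_\T^{s/2},\qquad C\lesssim1 .
\]
\end{lem}

\begin{proof}
For $T\in\T\cap\T'$ put $v_T=\eta_{\T'}(T)$. For the at most $\mu$ other elements of $\T$ put $v_T=0$. Let $w_T=|\eta_\T(T)-v_T|$. Lemma \ref{change} on $\T\cap\T'$ and H\"older's inequality on $\T\setminus\T'$ give $\sum w_T^s\lesssim\mu^{1-s/2}\eta_\T^s$. If $\eta_\T(T)\le\tau$, then $\eta_\T(T)\le v_T+\min(\tau,w_T)$. The claim follows from $\min(\tau,w_T)^2\le\tau^{2-s}w_T^s$.
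\end{proof}

\subsection{Main results}

\begin{thm}\label{main}
There are constants $C,c>0$, independent of $\theta$ and of the data $f,u_a,z$, such that every mesh $\T_k$ generated by Algorithm \ref{afem} satisfies
\begin{equation}\label{instance}
\E(\T_k)+\eta_k\le C\min\big\{\E(\T):\ \T\in\TT,\ \ \#\T-\#\T_0\le c\,\theta^2(\#\T_k-\#\T_0)\big\}.
\end{equation}
\end{thm}

\begin{proof}
Write $e_j=e(\T_j)$, which is nonincreasing. By \eqref{eeq} there is a constant $\kappa>2$ such that $e(\T')\le2e_j/\kappa$ implies $\eta_{\T'}\le\eta_j/2$. Apply Lemma \ref{lower} to $\T_j$ with $\tau$ equal to the largest indicator, and use \eqref{maxmark}. For every $\T'\ge\T_j$ with $e(\T')\le2e_j/\kappa$ we obtain
\begin{equation}\label{large}
(\#\T'-\#\T_j)^{1/2}\,\eta_j(T)\gtrsim\theta\eta_j\quad\forall\,T\in\M_j .
\end{equation}

The case $k=0$ follows from \eqref{eeq}, so let $k\ge1$. Let $\T_*\in\TT$ and $N=\#\T_*-\#\T_0$. We shall prove that
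\begin{equation}\label{goal}
e_k>\kappa\,e(\T_*)\quad\Longrightarrow\quad\#\T_k-\#\T_0\lesssim\theta^{-2}N .
\end{equation}
For small $c$, every mesh $\T$ in \eqref{instance} then satisfies $e_k\le\kappa e(\T)\le\kappa\E(\T)^2$, and \eqref{eeq} gives the theorem.

\emph{Step 1: comparison meshes.} Assume $e_k>\kappa e(\T_*)$. Let $k_0=0$, and let $k_{i+1}$ be the first iteration $j>k_i$ with $e_j\le e_{k_i}/\kappa$. If there is none, this index and all later ones are $\infty$. These indices may exceed $k$. For each $i$ with $k_i<k$ put
\[
\mathcal R_i=\begin{cases}\T_*\wedge\T_{k_{i+2}},&k_{i+2}<\infty,\\ \T_*,&k_{i+2}=\infty,\end{cases}
\qquad\mu_i=\#\big(\Bc(\mathcal R_i)\setminus\Bc(\T_{k_i})\big).
\]
The set counted by $\mu_i$ lies in $\Bc(\T_*)$. If $i'\ge i+2$ and $k_{i'}<k$, it also lies in $\Bc(\T_{k_{i'}})$, so it is disjoint from the set counted by $\mu_{i'}$. Hence
\begin{equation}\label{charge}
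\sum_i\mu_i\le2N .
\end{equation}

\emph{Step 2: counting in one period.} Put $k_i'=\min(k_{i+1},k)$ and $n_i=\#\T_{k_i'}-\#\T_{k_i}$. For $k_i\le j<k_i'$ we have $e_j>e_{k_i}/\kappa$ and $e_j\ge e_k$. By \eqref{elattice},
\[
e(\T_j\vee\mathcal R_i)\le e(\mathcal R_i)\le e(\T_*)+e_{k_i}/\kappa^2\le2e_j/\kappa .
\]
By (B2), $\#(\T_j\vee\mathcal R_i)-\#\T_j\le\mu_i$. So \eqref{large} and \eqref{eeq} give $\sqrt{\mu_i}\,\eta_j(T)\gtrsim\theta\eta_{k_i}>0$ for every $T\in\M_j$. We sum over $T$ and $j$, apply Lemma \ref{upper}, and divide by $\theta\eta_{k_i}$:
\begin{equation}\label{period}
\sum_{k_i\le j<k_i'}\#\M_j\lesssim\theta^{-1}\sqrt{\mu_in_i}.
\end{equation}

\emph{Step 3: summation.} Since $\sum_in_i=\#\T_k-\#\T_0$, it follows from (B4), \eqref{period} and \eqref{charge} that
\[
\#\T_k-\#\T_0\lesssim\theta^{-1}\sum_i\sqrt{\mu_in_i}\le\theta^{-1}(2N)^{1/2}(\#\T_k-\#\T_0)^{1/2}.
\]
This proves \eqref{goal}.
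\end{proof}

\begin{rem}\label{rates}
We have $\#\T_k-\#\T_0\ge k$, and $\E(\U_l)\to0$ by \eqref{eeq}. So Theorem \ref{main} gives $\E(\T_k)\to0$ and $\eta_k\to0$, which are the main results of \cite{xz}. It also gives all attainable rates. If the best total error with at most $N$ additional elements is bounded by $\mathcal A(N+1)^{-t}$ for all $N$, with $t>0$, then
\[
\E(\T_k)+\eta_k\le C\mathcal A\,(c\theta^2)^{-t}(\#\T_k-\#\T_0)^{-t},\qquad k\ge1 .
\]
The value $\theta=0$ has to be excluded, since \eqref{maxmark} then permits any marking.
\end{rem}

The constants in Theorem \ref{main} depend on $\beta$, which is small in practice. Our second main result confines this dependence to finitely many iterations. The use of compactness along the adaptive sequence follows \cite{bhp}.

\begin{thm}\label{robust}
There are constants $C,c>0$, independent of $\beta$, $\theta$ and the data, such that every run of Algorithm \ref{afem} satisfies \eqref{instance} for all but finitely many $k$.
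\end{thm}

\begin{proof}
We may assume that the algorithm does not stop. Let $\V_\infty$ be the closure of $\bigcup_k\V_{\T_k}$. It contains $U^*$ by Remark \ref{rates}. For an index $k_0$ to be chosen, put
\[
X=\{W\in\V_\infty:B(W,\cdot)=0\text{ on }\V_{\T_{k_0}}\},\qquad
\xi=\sup\{\|W\|_{0,\Gamma}:W\in X,\ \|W\|_A\le1\}.
\]
Let $P$ be the $A$-orthogonal projection onto the complement of $\V_{\T_{k_0}}$ in $\V_\infty$. By \eqref{coarsepart}, $\|W\|_{0,\Gamma}\lesssim\|PW\|_{0,\Gamma}$ on $X$. The self-adjoint operators $P$ tend strongly to zero as $k_0\to\infty$, and the trace map is compact. Hence $\xi\to0$.

Consider only meshes $\T$ with $\T_{k_0}\le\T\le\T_j$ for some $j$. Their errors $U^*-U_\T$, and all increments between them, lie in $X$. The parameter $\beta$ entered section 5.1 and the proof of Theorem \ref{main} only through \eqref{eeq}, Lemma \ref{riesz} and Theorem \ref{ls}. We show that for these meshes all three hold with constants independent of $\beta$, once $\xi$ is small enough in terms of $\beta$.

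First, for small $\xi$ every $W\in X$ satisfies $|b(W,\Phi)|\le\frac12\|W\|_A\|\Phi\|_A$ and $\beta^{-1}\|W\|_{0,\Gamma}\le\|W\|_A$. Take $W=U^*-U_\T$. Then $\|B(W,\cdot)\|_{H'}\approx_0\|W\|_A$, the flux error is at most $\|W\|_A$, and
\[
\|W\|_A^2\le2B(W,W)=2B(W,U^*-\Pi U^*)\le3\|W\|_A\|U^*-\Pi U^*\|_A .
\]
With \eqref{residual} and Lemma \ref{interp}, this proves \eqref{eeq} with $\approx_0$.

Second, $\|G|_X\|\lesssim\xi$. So for small $\xi$, \eqref{gram} gives Lemma \ref{riesz} with constants $2/3$ and $4/3$.

Third, in the notation of section \ref{secinc}, split $\psi_\lambda=\psi_\lambda'+\psi_\lambda''$ with $\psi_\lambda''=P_{\lambda-1}\psi_\lambda$. Then $\psi_\lambda'$ is an increment for the form $A$, of norm at most $1$. Also $\|\psi_\lambda''\|_A\lesssim\xi$, because $A(\psi_\lambda'',\cdot)=-b(\psi_\lambda,\cdot)$ on $\V_{\lambda-1}$. Define $M'$ and $M''$ as in \eqref{matrix}, with the respective entries
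\[
|\psi_\lambda'|_K'\qquad\text{and}\qquad|\psi_\lambda''|_K'+(1+\beta^{-1})2^{-l/2}\|\psi_\lambda\|_{0,\partial K\cap\Gamma}.
\]
Entrywise, $M\le M'+M''$ and $M''\le M+M'$. Neither $A$ nor $|\cdot|_K'$ involves $\beta$, so Theorem \ref{ls} for the form $A$ gives $\|M'\|_{\ell^s\to\ell^s}\lesssim_01$. The pieces $M_{mn}''$ satisfy \eqref{twobounds}, since those of $M$ and $M'$ do. A column of $M_{mn}''$ involves $\lesssim2^{dm}$ cells, all of one level. Its Euclidean norm is therefore $\lesssim\|\psi_\lambda''\|_A+\|\psi_\lambda\|_{0,\Gamma}\lesssim\xi$, and its sum is $\lesssim2^{dm/2}\xi$. Taking the geometric mean with \eqref{twobounds}, we get
\[
\|M_{mn}''\|_{\ell^1\to\ell^1}\lesssim\xi^{1/2}2^{dm/2-\sigma n/4}.
\]
Interpolation as before yields $\|M''\|_{\ell^s\to\ell^s}\lesssim\xi^{\vartheta/2}$. Thus $\|M\|_{\ell^s\to\ell^s}\lesssim_01$ for small $\xi$.

Fix $k_0$ accordingly and repeat the proof of Theorem \ref{main} starting from this $k_0$, now with $\kappa\lesssim_01$. All $k_i$ are finite, since $e_j\to0$. So each mesh $\T_j\vee\mathcal R_i$ lies between $\T_{k_0}$ and $\T_{k_{i+2}}$, as required. For every $\T_*\in\TT$ with $e_k>\kappa e(\T_*)$ we obtain
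\[
\#\T_k-\#\T_0\lesssim_0\sum_{j<k_0}\#\M_j+\theta^{-1}N^{1/2}(\#\T_k-\#\T_0)^{1/2}.
\]
For large $k$ the fixed sum is absorbed by the left side, which gives \eqref{goal} with $\lesssim_0$. We conclude as before, using that $e(\T)\le\E(\T)^2$ holds on all of $\TT$.
\end{proof}

\subsection{Generalizations to D\"orfler marking and the direct problem}

The maximum strategy was used only to obtain \eqref{large}. Any strategy with this property, for some $\kappa$, is therefore instance optimal.

\paragraph{The practical D\"orfler strategy.} Given $\theta\in(0,1)$, this strategy marks elements in decreasing order of their indicators, and stops as soon as $\eta_k(\M_k)\ge\theta\eta_k$.

\begin{thm}\label{dorfler}
For every $\theta\in(0,1)$, Theorems \ref{main} and \ref{robust} hold for the practical D\"orfler strategy, with $C$ and $c$ depending also on $\theta$.
\end{thm}

\begin{proof}
Let $\tau$ be the indicator of the last element marked at iteration $j$. The elements marked before it carry less than $\theta^2\eta_j^2$. Hence $\eta_j(\{T:\eta_j(T)\le\tau\})\ge(1-\theta^2)^{1/2}\eta_j$. Choose $\kappa$ so that $e(\T')\le2e_j/\kappa$ implies $\eta_{\T'}\le\frac12(1-\theta^2)^{1/2}\eta_j$. Every marked indicator is at least $\tau$, so Lemma \ref{lower} gives \eqref{large} with a constant depending on $\theta$. The rest of both proofs is unchanged.
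\end{proof}

\paragraph{The Poisson problem.} Consider $-\Delta u=f$ with $u\in H_0^1(\Omega)$, discretized by linear elements as in \cite{dks,li}. Put
\begin{align*}
\eta_\T(T)^2&=h_T^2\|f\|_{0,T}^2+\sum_{F\subset\partial T,\ F\not\subset\Gamma}h_F\|[\partial_nu_\T]\|_{0,F}^2,\\
\E(\T)^2&=\|\nabla(u-u_\T)\|_0^2+\sum_{T\in\T}h_T^2\|f-E_\T f\|_{0,T}^2 .
\end{align*}

\begin{thm}\label{poisson}
For the Poisson problem in any dimension $d\ge2$, with one prescribed bisection per marked element, \eqref{instance} holds for the maximum strategy with any $\theta\in(0,1]$. It also holds for the practical D\"orfler strategy with any $\theta\in(0,1)$, with constants depending on $\theta$.
\end{thm}

\begin{proof}
Take $H=H_0^1(\Omega)$, $\V_\T=V_\T\cap H$, $B=A=(\nabla\cdot,\nabla\cdot)$ and $|\cdot|_K=|\cdot|_K'$. Lemmas \ref{infsup} and \ref{riesz} are then immediate. In the definition of $\Pi$, set $\Pi W(y)=0$ at each boundary vertex $y$. Such a vertex lies on a boundary face $F$ of some element $T'$, and $\|\ell_{T'}\|_{0,F}=\|W-\ell_{T'}\|_{0,F}$. So the proof of Lemma \ref{interp} still applies. The functions $\Phi$ and $\Psi$ in Lemma \ref{interior}, and $IZ$ in Lemma \ref{far}, now vanish on $\Gamma$ and remain admissible. No other step depends on the boundary condition.
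\end{proof}

\section*{Concluding remarks}

We have shown that the adaptive flux reconstruction of \cite{lxz,xz} produces near-best meshes at every iteration. It needs no coarsening, no interior nodes, no modified indicators and no fine initial mesh.

The results have three limits. Optimality refers to the total error of the regularized triplet, which is the quantity the estimator measures, and not to the flux error alone. Theorem \ref{robust} gives no bound on the number of exceptional iterations, which may depend on $\beta$ and the data. Finally, we have not established \eqref{large} for the two equidistribution strategies considered in \cite{xz}, and we make no claim about their optimality.

\begin{thebibliography}{99}

\bibitem{br} I. Babu\v{s}ka and W. Rheinboldt, \textit{Error estimates for adaptive finite element computations}, SIAM J. Numer. Anal., 15 (1978), 736--754.

\bibitem{bh} M. Bebendorf and W. Hackbusch, \textit{Existence of $\mathcal H$-matrix approximants to the inverse FE-matrix of elliptic operators with $L^\infty$-coefficients}, Numer. Math., 95 (2003), 1--28.

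\bibitem{bhp} A. Bespalov, A. Haberl and D. Praetorius, \textit{Adaptive FEM with coarse initial mesh guarantees optimal convergence rates for compactly perturbed elliptic problems}, Comput. Methods Appl. Mech. Engrg., 317 (2017), 318--340.

\bibitem{bdd} P. Binev, W. Dahmen and R. DeVore, \textit{Adaptive finite element methods with convergence rates}, Numer. Math., 97 (2004), 219--268.

\bibitem{ckns} J. M. Casc\'on, C. Kreuzer, R. H. Nochetto and K. G. Siebert, \textit{Quasi-optimal convergence rate for an adaptive finite element method}, SIAM J. Numer. Anal., 46 (2008), 2524--2550.

\bibitem{dgs} L. Diening, L. Gehring and J. Storn, \textit{Adaptive mesh refinement for arbitrary initial triangulations}, arXiv:2306.02674.

\bibitem{dks} L. Diening, C. Kreuzer and R. Stevenson, \textit{Instance optimality of the adaptive maximum strategy}, Found. Comput. Math., 16 (2016), 33--68.

\bibitem{ds} L. Diening and J. Storn, \textit{Optimal AFEM convergence for any bulk parameter smaller than one}, arXiv:2610.39719, 2026.

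\bibitem{dor} W. D\"orfler, \textit{A convergent adaptive algorithm for Poisson's equation}, SIAM J. Numer. Anal., 33 (1996), 1106--1124.

\bibitem{feischl} M. Feischl, \textit{Inf-sup stability implies quasi-orthogonality}, Math. Comp., 91 (2022), 2059--2094.

\bibitem{gk} I. C. Gohberg and M. G. Krein, \textit{Theory and Applications of Volterra Operators in Hilbert Space}, Amer. Math. Soc., Providence, 1970.

\bibitem{gy} W. Gong and N. Yan, \textit{Adaptive finite element method for elliptic optimal control problems: convergence and optimality}, Numer. Math., 135 (2017), 1121--1170.

\bibitem{ip} M. Innerberger and D. Praetorius, \textit{Instance-optimal goal-oriented adaptivity}, arXiv:1907.13035.

\bibitem{ks} C. Kreuzer and M. Schedensack, \textit{Instance optimal Crouzeix--Raviart adaptive finite element methods for the Poisson and Stokes problems}, arXiv:1404.3065.

\bibitem{lxz} J. Li, J. Xie and J. Zou, \textit{An adaptive finite element reconstruction of distributed fluxes}, Inverse Problems, 27 (2011), 075009.

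\bibitem{li} Y. Li, \textit{Rate optimality of AFEM with maximum marking}, arXiv:2611.03387, 2026.

\bibitem{stev} R. Stevenson, \textit{Optimality of a standard adaptive finite element method}, Found. Comput. Math., 7 (2007), 245--269.

\bibitem{stev1} R. Stevenson, \textit{The completion of locally refined simplicial partitions created by bisection}, Math. Comp., 77 (2008), 227--241.

\bibitem{veeser} A. Veeser, \textit{Approximating gradients with continuous piecewise polynomial functions}, Found. Comput. Math., 16 (2016), 723--750.

\bibitem{ver} R. Verf\"urth, \textit{A Posteriori Error Estimation Techniques for Finite Element Methods}, Oxford University Press, Oxford, 2013.

\bibitem{xiezou} J. Xie and J. Zou, \textit{Numerical reconstruction of heat fluxes}, SIAM J. Numer. Anal., 43 (2005), 1504--1535.

\bibitem{xz} Y. Xu and J. Zou, \textit{Convergence of an adaptive finite element method for distributed flux reconstruction}, Math. Comp., 84 (2015), 2645--2663; arXiv:1309.2101.

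\bibitem{zhang} T. Zhang, \textit{Sparse recovery with orthogonal matching pursuit under RIP}, IEEE Trans. Inform. Theory, 57 (2011), 6215--6221.

\end{thebibliography}
\end{document}
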